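\documentclass{amsart}
\usepackage{amssymb,amsfonts,mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{tconj}{Transversality Conjecture}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\theoremstyle{definition}
\newtheorem{notns}[thm]{Notations}
\newtheorem{exmp}[thm]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\rank}{rank}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bT}{\mathbf{T}}
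\newcommand{\wt}{\widetilde}
\newcommand{\ep}{\varepsilon}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title[Intersection Multiplicity and Transversality]{Intersection Multiplicity and Transversality over Arbitrary Regular Local Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that over every regular local ring, ramified or not, Serre's intersection multiplicity of two modules of complementary dimension is at least the product of their Hilbert-Samuel multiplicities. For equidimensional modules, equality holds exactly when the tangent cones meet only at the origin. This settles a conjecture of Skalit. When the cones have a larger intersection, we give a stronger bound in terms of the blowup, and show that it is attained.
\end{abstract}
\maketitle

\section*{Introduction}
Let $(A,\fm)$ be a regular local ring with residue field $k$, and let $M$ and $N$ be nonzero finitely generated $A$-modules with $\ell(M\otimes_AN)<\infty$. Serre \cite{Serre} attached to them the integer
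\[ \chi^A(M,N)=\sum_{i\ge0}(-1)^i\ell(\Tor_i^A(M,N)) \]
and showed that $\dim M+\dim N\le\dim A$. When this inequality is strict, $\chi^A(M,N)=0$ by the vanishing theorem of Roberts \cite{Roberts} and Gillet--Soul\'e \cite{GS}. When it is an equality, we call $(M,N)$ a \emph{complementary pair}. Gabber proved that $\chi^A(M,N)$ is never negative (see \cite{Berthelot,Hochster}). Its positivity for complementary pairs, the last of Serre's conjectures, was proved in 2026 by OpenAI \cite{OpenAI} with perfectoid methods. Ma \cite{Ma} has since shortened that proof, and Lau \cite{Lau} has found one along Gabber's lines.

Geometry predicts more than positivity. Write $e(-)$ for Hilbert-Samuel multiplicity and $\gr$ for the $\fm$-adic associated graded, and put
\[ \mu=e(M)e(N),\qquad \tau=\dim(\gr M\otimes_{\gr A}\gr N). \]
Thus $\tau$ is the dimension of the intersection of the two tangent cones.

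\begin{tconj}[{Skalit \cite[Conjecture I]{Sk1}}]
For a complementary pair of equidimensional modules, $\chi^A(M,N)\ge\mu$, with equality if and only if $\tau=0$.
\end{tconj}

The inequality is due to Serre when $A$ contains a field. For unramified $A$ it is the main theorem of \cite{Sk1}, where it is noted that Gabber also knew it. Tennison \cite{Tennison} showed that $\tau=0$ implies equality. The converse was proved in equal characteristic in \cite{Sk1}. For unramified $A$ it was obtained under additional hypotheses, for instance $\tau\le1$ \cite{Sk1,Sk2}. For ramified $A$, the theorems of \cite{OpenAI,Ma,Lau} say that $\chi^A(M,N)\ge1$; Ma's argument also gives a lower bound by a Hilbert-Kunz multiplicity when one factor has characteristic $p$. We know of no earlier proof of the inequality in the ramified case. Our first result supplies one.

\begin{mthm}\label{A}
For every complementary pair $(M,N)$ over every regular local ring $A$, we have $\chi^A(M,N)\ge e(M)e(N)$.
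\end{mthm}

Gabber's method expresses $\chi^A$ through the Segre class of the ideal $I$ of a regular alteration. We compare this with the Segre class of $I+\fm$. The second class yields exactly $\mu$, and the difference is a sum of Chern numbers of semipositive bundles. The comparison is made in Section 2, and Theorem \ref{A} is proved in Section 3.2. The argument does not use the positivity theorem, so it also gives a new proof of it.

A closer study of the difference gives the rest of the conjecture, in quantitative form.

\begin{mthm}\label{B}
Let $(M,N)$ be a complementary pair of equidimensional modules over any regular local ring $A$. Then
\[ \chi^A(M,N)\ \ge\ \mu\left(1+\frac1\mu\right)^{\tau}\ \ge\ e(M)e(N)+\dim(\gr M\otimes_{\gr A}\gr N), \]
and $\chi^A(M,N)=\mu$ if $\tau=0$. In particular, the Transversality Conjecture is true.
\end{mthm}

Let $\wt X$ be the blowup of $X=\Spec A$ at the closed point, with exceptional divisor $E\cong\PP^{\dim A-1}_k$. If $M=\cO_Y$ and $N=\cO_Z$ for integral subschemes $Y$ and $Z$, then $\chi^A(M,N)-\mu$ is the intersection number of the strict transforms $\wt Y$ and $\wt Z$ on $\wt X$ \cite[Example 20.4.3]{Fulton}. Dutta \cite{Dutta} studied whether this number is always nonnegative. By Theorem \ref{B} it is, and it is positive as soon as $\wt Y$ meets $\wt Z$.

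The size of this number is governed by the way in which the strict transforms meet. Let $\wt M$ be the sheaf on $\wt X$ associated with $\bigoplus\fm^jM$, and put $\Sigma=\Supp\wt M\cap\Supp\wt N$. This is a closed subset of $E$ of dimension $\tau-1$, empty if $\tau=0$. Let $C$ be an irreducible component of $\Sigma$, with generic point $\eta$. Define $e_C(M)$ to be the multiplicity of the $\cO_{\wt X,\eta}$-module $\wt M_\eta$ if this module has the largest possible dimension, $\dim M-\dim C$, and to be $0$ otherwise. For equidimensional $M$ we always have $e_C(M)\ge1$. Summing over the components of dimension $i$, put
\[ \sigma_i=\sum_{\dim C=i}\deg(C)\,e_C(M)\,e_C(N). \]

\begin{mthm}\label{C}
Let $(M,N)$ be a complementary pair over a regular local ring $A$ with perfect residue field. Then
\begin{itemize}
\item[(a)] $\chi^A(M,N)\ge\mu+\sum_{i\ge0}(i+1)\sigma_i$;
\item[(b)] $\chi^A(M,N)\ge\mu\,(1+\sigma_{\tau-1}/\mu)^\tau$ if $\tau\ge1$.
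\end{itemize}
\end{mthm}

For every such $A$ and every possible $\tau\ge1$, there are infinitely many pairs for which (b) is an equality. The coefficients in (a) are also best possible (Example \ref{sharp}). For plane curves, (a) consists of the first two stages of Max Noether's formula. On a smooth variety over a field, Fulton and Lazarsfeld bound $\chi^A-\mu$ from below by means of the degrees of the components of $\Sigma$ (\cite{FL}, \cite[\S12.4]{Fulton}). We know of no earlier source for the factors $i+1$ or for (b), even in that setting.

Theorems \ref{B} and \ref{C} are consequences of a single convexity statement. It is modelled on Teissier's inequalities for mixed multiplicities \cite{Teissier}.

\begin{mthm}\label{D}
In the situation of Theorem \ref{C}, there are rational numbers $\ep_0\ge\ep_1\ge\cdots$ such that $\ep_0=\chi^A(M,N)$, $\ep_i=\mu$ for $i\ge\tau$, and
\[ \ep_i\ \ge\ \frac{\ep_{i+1}^2}{\ep_{i+2}}+\sigma_i\qquad\text{for all } i\ge0. \]
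\end{mthm}

The terms $\sigma_i$ are produced in Section 3.3. Theorems \ref{B}, \ref{C} and \ref{D} are proved in Section 3.4.

The use of alterations and of global generation is Gabber's. Alterations that dominate the blowup occur in Kurano--Roberts \cite{KR}. The work closest to ours is \cite[\S5]{Lau}, which contains the bundles of Notations \ref{setup} and the description of the normal cone in Proposition \ref{smooth}. Lau uses them to prove positivity when the sum of the tangent cones is dense, and reaches that case by a symmetric cover. We use no cover.

\section{Some Remarks on Characteristic Classes and Resolutions}

\subsection{Conventions}
As in \cite{Lau}, a local ring is called \emph{geometric} if it is essentially of finite type over a complete discrete valuation ring. We use the intersection theory of \cite[Ch.~1--6]{Fulton} for schemes of finite type over a geometric regular local ring $B$; see \cite[\S20.1]{Fulton}. The dimension of an integral scheme whose generic point lies over $\fp$ is $\dim B/\fp$ plus the transcendence degree of its function field over that of $B/\fp$.

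For a class $\alpha$ on a proper scheme lying over the closed point, $\int\alpha$ is the degree of its zero-dimensional part over the residue field of $B$. We write $\int_V\gamma$ for $\int\gamma\cap[V]$. A Cartier divisor and its first Chern class are denoted by the same letter. Projective bundles parametrize lines.

An \emph{alteration} is a proper, surjective, generically finite morphism of integral schemes. By de Jong \cite[Thms.~4.1 and 6.5]{deJong}, every integral projective $B$-scheme has a projective alteration with regular source. By blowing up first, we can make finitely many given nonzero ideals invertible on it. If $f\colon V'\to V$ is an alteration of degree $\delta$, and the inverse image of a closed subscheme $V_0\subsetneq V$ is a Cartier divisor $D$, then Segre classes satisfy
\begin{equation}\label{segre}
\delta\, s(V_0,V)=f_*\frac{[D]}{1+D}
\end{equation}
\cite[\S4.2]{Fulton}. The Segre class of the closed point in an integral closed subscheme $Y\subseteq\Spec B$ has degree $e(Y)=e(\cO_Y)$ \cite[\S4.3]{Fulton}.

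\subsection{Semipositive Bundles}
Let $S$ be a projective scheme over a field. In this paper a vector bundle $Q$ on $S$ is called \emph{semipositive} if it is globally generated, or if the field has characteristic $p>0$ and the pullback $\Fr^*Q$ by the absolute Frobenius is globally generated. Pullbacks and quotient bundles of semipositive bundles are semipositive.

\begin{lem}\label{chern}
Let $Q$ be semipositive, and let $h$ be the first Chern class of a globally generated line bundle. Then $\int_Vh^ic(Q)\ge0$ for every subvariety $V\subseteq S$ and every $i\ge0$.
\end{lem}
\begin{proof}
Chern classes of globally generated bundles take nonnegative cycles to nonnegative cycles \cite[\S12.1]{Fulton}. By the splitting principle, $c_j(\Fr^*Q)=p^jc_j(Q)$.
\end{proof}

\begin{lem}\label{extension}
Let $0\to L\to\cV\to\cN\to0$ be an exact sequence of vector bundles on $S$. Assume that $L^\vee$ is a globally generated line bundle and that $\cN$ is semipositive. Put $\zeta=c_1(\cO(1))$ on $\PP(\cV)$. Then $\int_Vc(\cN)/(1-\zeta)\ge0$ for every subvariety $V\subseteq\PP(\cV)$.
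\end{lem}
\begin{proof}
The zero scheme of $\cO(-1)\to\cN$ is $\PP(L)$, and there $\cO(1)=L^\vee$. If $V\subseteq\PP(L)$, apply Lemma \ref{chern}. Otherwise, let $V'$ be the blowup of $V$ along $V\cap\PP(L)$, with exceptional divisor $\Gamma$. On $V'$, the line bundle $\cO(-1)\otimes\cO(\Gamma)$ is a subbundle of $\cN$, with semipositive quotient $Q$. Since $c(\cN)=(1-\zeta+\Gamma)c(Q)$, we get
\[ \int_V\frac{c(\cN)}{1-\zeta}=\int_{V'}c(Q)+\int_\Gamma\frac{c(Q)}{1-\zeta}. \]
On $\Gamma$ we have $\cO(1)=L^\vee$, so both terms are nonnegative by Lemma \ref{chern}.
\end{proof}

We shall also need the linear algebra behind Zariski's lemma on fibres.

\begin{lem}\label{zariski}
Let $\Gamma_1,\dots,\Gamma_l$ be a basis of a real vector space with a symmetric bilinear form such that $\langle\Gamma_a,\Gamma_b\rangle\ge0$ for $a\ne b$. Suppose that some $\Gamma=\sum c_a\Gamma_a$ with all $c_a>0$ satisfies $\langle\Gamma_a,\Gamma\rangle\le0$ for every $a$. Then the form is negative semidefinite.
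\end{lem}
\begin{proof}
Rescale so that all $c_a=1$. For $u=\sum u_a\Gamma_a$ we have
\[ \langle u,u\rangle=\sum_au_a^2\langle\Gamma_a,\Gamma\rangle-\sum_{a<b}(u_a-u_b)^2\langle\Gamma_a,\Gamma_b\rangle\le0.\qedhere \]
\end{proof}

\subsection{Perturbing a Resolution}
Let $(B,\fn)$ be a regular local ring, and let $F$ be a finite free resolution of a module $M$. Giving weights to the basis elements of the $F_i$ defines shifted $\fn$-adic filtrations. Call $F$ \emph{standard} if the weights in $F_0$ are zero, the differentials respect the filtrations, and $\gr F$ is a resolution of $\gr M$. A standard resolution is obtained by lifting a finite graded free resolution of $\gr M$. Conversely, if a finite free complex $F$ is filtered in this way and $\gr F$ is acyclic, then $F$ is a standard resolution of $H_0(F)$. The next lemma is of a well-known kind; compare \cite{Eisenbud}.

\begin{lem}\label{perturb}
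Let $F$ be a finite free resolution of $M$ over $B$. There is an integer $j\ge2$ with the following property. Let $F'$ be a finite free complex over a regular local ring $(B',\fn')$, and suppose given compatible isomorphisms
\[ B/\fn^j\cong B'/\fn'^j,\qquad F/\fn^jF\cong F'/\fn'^jF'. \]
Then $F'$ is a resolution of $M'=H_0(F')$, and $\gr M'\cong\gr M$ over $\gr B'\cong\gr B$. If $F$ is standard, then so is $F'$, with the same weights.
\end{lem}
\begin{proof}
Suppose that $F$ is standard. Take $j$ larger than all differences of weights, and transport the bases to $F'$. A matrix entry from weight $a'$ to weight $a$ lies in $\fn^{a'-a}$, and its class modulo $\fn^{a'-a+1}$ is determined by $F/\fn^jF$. So $F'$ is filtered and $\gr F'\cong\gr F$, which proves the assertions.

In general, $F$ becomes isomorphic to a standard resolution after a split exact free complex is added to it. Add the same complex to $F'$.
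\end{proof}

\section{Multiplicities along an Alteration}
In this section the dimensions of the two subschemes need not be complementary. This will allow us to use the results twice, once on $X$ and once at the generic points of $\Sigma$.

\begin{notns}\label{setup}
Let $(B,\fn)$ be a geometric regular local ring with tangent space $\bT$. Let $Y,Z\subseteq\Spec B$ be integral closed subschemes of dimensions $r,s\ge1$ that meet only in the closed point. Write $\bC_Z\subseteq\bT$ for the tangent cone of $Z$. We fix:
\begin{itemize}
\item[(i)] a projective alteration $W\to Y$ of degree $\delta$, with $W$ regular and $\fn\cO_W$ invertible;
\item[(ii)] an integral quasi-projective $B$-scheme $\Pi$, flat and a local complete intersection over $B$, such that $\Pi_Z=\Pi\times_BZ$ is integral;
\item[(iii)] a regular closed embedding $W\subseteq\Pi$ over $B$, with ideal $I$ and normal bundle $\cN$.
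\end{itemize}
The closed fibre $S$ of $W$ is a Cartier divisor of dimension $r-1$. The dual of its normal bundle $L=\cO_W(S)|_S$ is generated by $\fn$. In $\Pi$, the scheme $S$ is regularly embedded with ideal $J=I+\fn\cO_\Pi$. Let $\cV$ be the normal bundle of this embedding. We have an exact sequence and, from $\fn\subseteq J$, a map of bundles:
\[ 0\to L\to\cV\to\cN|_S\to0,\qquad\lambda\colon\cV\to\bT\times S. \]
Both $I$ and $J$ cut out subschemes of $\Pi_Z$ with support $S$. We may therefore put
\[ \Phi(I)=\int c(\cN)\cap s(W\cap\Pi_Z,\Pi_Z),\qquad\Phi(J)=\int c(\cN)\cap s(S,\Pi_Z). \]
\end{notns}

\subsection{Comparing the Two Ideals}
Let $Z'\to\Pi_Z$ be a projective alteration, of degree $\delta'$, on which $I$, $J$ and $\fn$ define Cartier divisors $D_I$, $D_J$ and $D_\fn$. Put
\[ R=D_I-D_J,\qquad H=D_\fn-D_J,\qquad h=-D_\fn. \]
Because $J=I+\fn\cO_\Pi$, the divisors $R$ and $H$ are effective and \emph{disjoint}. The line bundle $\cO(-D_\fn)$ is generated by $\fn$. On $D_I$, the surjection $I/I^2\to\cO(-D_I)$ makes $\cO(D_I)$ a subbundle of $\cN$. Let $Q$ be the quotient, so that $c(Q)=c(\cN)/(1+D_I)$.

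\begin{prop}\label{compare}
We have
\[ \delta'\bigl(\Phi(I)-\Phi(J)\bigr)=\sum_{i\ge0}\int_Rh^ic(Q). \]
If $\cN|_S$ is semipositive, then every term of the sum is nonnegative.
\end{prop}
\begin{proof}
In the Chow group of $D_I$ we have $D_J\cdot[D_I]=D_I\cdot[D_J]$ \cite[Thm.~2.4]{Fulton}. Hence
\[ \frac{[D_I]}{1+D_I}-\frac{[D_J]}{1+D_J}=\frac{[R]}{(1+D_I)(1+D_J)}. \]
Since $R$ does not meet $H$, the class $D_J$ equals $-h$ on $R$. Multiply by $c(\cN)$, take degrees, and use \eqref{segre}. This gives the formula.

Every component of $R$ maps to $S$. If $\cN|_S$ is semipositive, then so is the restriction of $Q$ to each component, and Lemma \ref{chern} applies.
\end{proof}

\subsection{A Smooth Ambient Scheme}
\begin{prop}\label{smooth}
Suppose that $\Pi$ is smooth over $B$. Then $\lambda$ is surjective, the normal cone to $S$ in $\Pi_Z$ is $\lambda^{-1}(\bC_Z\times S)$, and
\[ \Phi(J)=\delta\,e(Y)e(Z). \]
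\end{prop}
\begin{proof}
The local rings of $S$ are complete intersections, and the closed fibre $\Pi_0$ of $\Pi$ is regular. So locally along $S$ we have $J=\fn\cO_\Pi+(g_1,\dots,g_a)$, where the $g_j$ form a regular sequence on $\Pi_0$. A regular system of parameters of $B$, followed by the $g_j$, is then a regular sequence generating $J$. Thus $\lambda$ is surjective, and the map $(g_1,\dots,g_a)$ from $\Pi$ to $\mathbb A^a_B$ is flat along $S$. Normal cones commute with flat base change, so the cone is as stated.

By \cite[Example 4.1.6]{Fulton},
\[ s(S,\Pi_Z)=c(\ker\lambda)^{-1}\cap s(\bC_Z\times S)=e(Z)\,c(\cV)^{-1}\cap[S]. \]
Since $c(\cV)=c(L)c(\cN)$, we obtain $\Phi(J)=e(Z)\int_Sc(L)^{-1}$. The last integral equals $\delta\,e(Y)$, by \eqref{segre} applied to $W\to Y$.
\end{proof}

\subsection{A Singular Ambient Scheme}
On the blowup we shall meet a scheme $\Pi$ that is not smooth. In that case an inequality survives. It plays the part that the inequality $e(M\widehat\otimes N)\ge e(M)e(N)$ over a discrete valuation ring plays in \cite{Sk1}.

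\begin{prop}\label{singular}
Suppose that $\cN|_S$ is semipositive, that $\dim\Pi_Z\ge r$, and that the cokernel of $\lambda$ has dimension at most one at every point of $S$. Then
\[ \Phi(I)\ge\Phi(J)\ge\delta\,e(Y)e(Z). \]
\end{prop}
\begin{proof}
The first inequality is Proposition \ref{compare}. For the second, put $d=\dim\Pi_Z$. Embed $\Pi$ as a closed subscheme of an open subset $\Pi^+$ of a projective space over $B$. This embedding is regular. Let $\cG$ be its normal bundle and $g$ its codimension. By flatness, $\Pi_Z\subseteq\Pi_Z^+$ is also regular of codimension $g$. Let $\cV^+$ be the normal bundle of $S$ in $\Pi^+$, and let $\bC\subseteq\cV$ and $\bC^+\subseteq\cV^+$ be the normal cones to $S$ in $\Pi_Z$ and $\Pi_Z^+$. The embedding
\[ j\colon\Bl_S\Pi\hookrightarrow\Bl_S\Pi^+ \]
is regular of codimension $g$ \cite[B.6.10]{Fulton}. Its restriction to the exceptional divisor is $\PP(\cV)\subseteq\PP(\cV^+)$, the zero scheme of a regular section of $\cG\otimes\cO(1)$.

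Consider the intersection of $\Bl_S\Pi$ with $\Bl_S\Pi_Z^+$. Away from the exceptional divisor it is $\Pi_Z-S$. By Proposition \ref{smooth} for $\Pi^+$, it meets the exceptional divisor in the projectivization of $\cV\cap\bC^+=\lambda^{-1}(\bC_Z\times S)$. The hypothesis on $\lambda$ gives
\[ \dim\lambda^{-1}(\bC_Z\times S)\le\dim S+s+(\rank\cV-\dim B+1)=d+1. \]
So the intersection has dimension $d$ and is proper. The multiplicities of a proper intersection are Samuel multiplicities, hence positive. Therefore
\[ j^![\Bl_S\Pi_Z^+]=[\Bl_S\Pi_Z]+\alpha, \]
where $\alpha$ is a nonnegative $d$-cycle on $\PP(\cV)$.

Now intersect with the exceptional divisor, whose normal bundle is $\cO(-1)$. This operation commutes with $j^!$ \cite[Thm.~6.4]{Fulton}. With $\zeta=c_1(\cO(1))$, we obtain on $\PP(\cV^+)$ the relation
\[ c_g(\cG\otimes\cO(1))\cap[\PP(\bC^+)]=[\PP(\bC)]-\zeta\cap\alpha. \]
Divide by $1-\zeta$ and push forward along $\pi\colon\PP(\cV^+)\to S$. Classes of dimension at least $d$ push forward to zero, since $d>\dim S$. In particular $\pi_*\alpha=0$. Moreover $c_g(\cG\otimes\cO(1))/(1-\zeta)$ and $c(\cG)/(1-\zeta)$ agree in degrees $\ge g$, and $\PP(\bC^+)$ has dimension $d+g-1$. It follows that
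\[ s(S,\Pi_Z)=c(\cG)\cap s(S,\Pi_Z^+)+\pi_*\frac{\alpha}{1-\zeta}. \]

Finally, multiply by $c(\cN)$ and take degrees. The normal bundle of $W$ in $\Pi^+$ has total Chern class $c(\cN)c(\cG)$, so the first term contributes $\delta\,e(Y)e(Z)$ by Proposition \ref{smooth}. The second term is nonnegative by Lemma \ref{extension}.
\end{proof}

\section{Serre Intersection Multiplicity}
Throughout this section $(M,N)$ is a complementary pair over $A$, and $n=\dim A$. By the \emph{invariants} of the pair we mean $n$, $\dim M$, $\dim N$, $\chi^A(M,N)$, $\mu$ and $\tau$.

\subsection{Reduction to the Geometric Case}
\begin{lem}\label{basechange}
There is a flat local extension $A\to A'$, with $A'$ complete regular and with residue field $\overline k$, that preserves the invariants and equidimensionality. If $k$ is perfect, it also preserves the $\sigma_i$.
\end{lem}
\begin{proof}
Take a complete flat local extension with residue field $\overline k$ whose maximal ideal is $\fm A'$ \cite[$0_{\mathrm{III}}$, 10.3.1]{EGA}. It preserves lengths and tensors associated graded modules with $\overline k$, so it preserves the invariants. It preserves equidimensionality because the minimal primes of $\fp A'$ have the same height as $\fp$.

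If $k$ is perfect and $C$ is a component of $\Sigma$, then $C\otimes_k\overline k$ is reduced, and the degrees of its components add up to $\deg C$. At the generic point of each of them, the map of local rings of the blowups is flat and extends the maximal ideal to the maximal ideal. So the numbers $e_C$ are unchanged.
\end{proof}

The passage to a geometric ring is part of Gabber's proof \cite{Berthelot,Hochster}. We need to check that it can also preserve $\mu$, $\tau$ and the $\sigma_i$.

\begin{prop}\label{approx}
Suppose that $A$ is complete and $k$ is algebraically closed. There is a complementary pair $(M',N')$, over a geometric regular local ring $A'$ with residue field $k$, that has the same invariants and the same $\sigma_i$ as $(M,N)$.
\end{prop}
\begin{proof}
By Cohen's theorem, $A=A^+/(f)$ with $A^+=\Lambda[[x_1,\dots,x_n]]$. Here $\Lambda$ is a complete discrete valuation ring with residue field $k$, and the $x_i$ map to a regular system of parameters of $A$. Let $\fm^+$ be the maximal ideal of $A^+$; then $f\notin(\fm^+)^2$.

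Choose standard resolutions $F$ of $M$ and $G$ of $N$, and put $K=F\otimes_AG$. Since $K$ has homology of finite length, there is an $a\ge1$ such that every $x_i^a$ is null-homotopic on $K$. Lift the differentials and the homotopies to $A^+$. That $F$ and $G$ are complexes, and that the homotopy identities hold, is expressed by finitely many polynomial equations over $\Lambda[x]$. The unknowns are $f$, the matrix entries, and the coefficients of $f$ in these congruences.

For any $j\ge2$, Artin's theorem \cite[Thm.~1.10]{Artin} gives a solution in the henselization of $\Lambda[x]$ at the origin of the closed fibre that is congruent to ours modulo $(\fm^+)^j$. It lies in some local \'etale neighbourhood. Dividing that neighbourhood by the new element $f'$, we get a geometric regular local ring $(A',\fm')$ and complexes $F'$, $G'$ over it. These agree with $A$, $F$, $G$ modulo the $j$-th powers of the maximal ideals, and every $x_i^a$ is null-homotopic on $K'=F'\otimes G'$. We show that $M'=H_0(F')$ and $N'=H_0(G')$ have the required properties when $j$ is large.

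By Lemma \ref{perturb}, $F'$ and $G'$ are standard resolutions, $\gr M'\cong\gr M$, and $\gr N'\cong\gr N$. So the dimensions, $\mu$ and $\tau$ are preserved.

Tensoring $K$ with the Koszul complex on a null-homotopic element gives $K\oplus K[1]$. Hence $K/(x_1^a,\dots,x_n^a)K$ is quasi-isomorphic to $\bigoplus_lK[l]^{\binom nl}$, and likewise for $K'$. For $j\ge na$ the two quotient complexes are isomorphic. So $H_i(K')$ has finite length, and the polynomials $\sum\ell(H_i(K))z^i$ and $\sum\ell(H_i(K'))z^i$ agree after multiplication by $(1+z)^n$. They are therefore equal, and $\chi$ is preserved.

It remains to treat the $\sigma_i$. The set $\Sigma\subseteq\PP^{n-1}_k$ depends only on $\gr M$ and $\gr N$. The Rees complex of $F$ gives a locally free resolution $\wt F$ of $\wt M$, and similarly for $F'$. Work on the blowup of $\Spec A^+$, with local equation $t$ for the exceptional divisor. There $\wt X$ is cut out by $f/t$. The matrix entries of $\wt F$ are of the form $u/t^b$, where $u$ lifts an entry of $F$ and $b$ is a difference of weights. Consequently, for any given $l$, the pairs $(\wt X,\wt F)$ and $(\wt X',\wt F')$ agree modulo $t^l$ once $j$ is large. Apply Lemma \ref{perturb} to $\wt F_\eta$ at each of the finitely many generic points $\eta$ of $\Sigma$. It shows that $\wt M_\eta$ and $\wt M'_\eta$ have the same dimension and multiplicity. The same holds for $N$.
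\end{proof}

\begin{cor}\label{reduction}
It suffices to prove Theorems \ref{A} and \ref{D} when $A$ is geometric, $k$ is algebraically closed, and $M=\cO_Y$ and $N=\cO_Z$ for integral subschemes $Y,Z\subseteq X$ of positive dimension.
\end{cor}
\begin{proof}
Lemma \ref{basechange} and Proposition \ref{approx} take care of the ring. If $\dim M=0$, then $\tau=0$ and $\chi^A(M,N)=\ell(M)\rank N=\mu$, so we may take all $\ep_i=\mu$. The case $\dim N=0$ is symmetric.

Otherwise, let $Y$ and $Z$ run over the components of maximal dimension of $\Supp M$ and $\Supp N$. Let $w_{YZ}$ be the product of the lengths of $M$ and $N$ at their generic points. By the vanishing theorem and the additivity of multiplicities,
\[ \chi^A(M,N)=\sum w_{YZ}\,\chi^A(\cO_Y,\cO_Z),\qquad\mu=\sum w_{YZ}\,e(Y)e(Z). \]
This reduces Theorem \ref{A} to the pairs $(Y,Z)$.

Each $\wt Y\cap\wt Z$ is contained in $\Sigma$, so $\tau(Y,Z)\le\tau$. A component of $\Sigma$ is a component of every $\wt Y\cap\wt Z$ that contains it. As the numbers $e_C$ are additive too, we get $\sigma_i\le\sum w_{YZ}\,\sigma_i(Y,Z)$. Now put $\ep_i=\sum w_{YZ}\,\ep_i(Y,Z)$. The function $u^2/v$ is convex and homogeneous of degree one for $v>0$, so the inequalities of Theorem \ref{D} pass to this sum.
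\end{proof}

\subsection{The Lower Bound}
Until the end of the proof of Theorem \ref{D}, we work in the situation of Corollary \ref{reduction}. Put $r=\dim Y$ and $s=\dim Z$, so that $r+s=n$ and $\Sigma=\wt Y\cap\wt Z$.

Choose a projective alteration $W\to Y$ of degree $\delta$, with $W$ regular, that factors through $\wt Y$. We also require the ideal of each component of $\Sigma$ to become invertible on $W$. Embed $W$ in $P=\PP^m_A$ with $m\ge r$. We are then in the setting of Notations \ref{setup}, with $B=A$ and $\Pi=P$. The rank of $\cN$ and the dimension of $P_Z$ are both equal to $\nu=m+s$.

The next two lemmas are the substance of Gabber's argument. The second is usually stated for ramified rings. Since adjoining a root of $p$ can change multiplicities, we treat the unramified case directly, by means of a $p$-derivation (compare \cite{Saito}).

\begin{lem}\label{gabber1}
$\Phi(I)=\delta\,\chi^A(\cO_Y,\cO_Z)$.
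\end{lem}
\begin{proof}
Let $\chi^P$ be the Euler characteristic of $\mathbf R\Gamma(P,\cO_W\otimes^{\mathbf L}\cO_{P_Z})$. By the projection formula, $\chi^P=\sum(-1)^i\chi^A(H^i(W,\cO_W),\cO_Z)$. The alternating sum of the ranks of the $\cO_Y$-modules $H^i(W,\cO_W)$ is $\delta$. So $\chi^P=\delta\,\chi^A(\cO_Y,\cO_Z)$ by the vanishing theorem.

The spectral sequence of the $I$-adic filtration shows that $\chi^P$ is also the Euler characteristic of the derived restriction of $\gr_I\cO_{P_Z}$ to the zero section of $\cN$ (\cite[\S6.1.4]{Berthelot}, \cite[\S4.1]{Lau}). This sheaf has a finite filtration by coherent sheaves on the total space of $\cN|_S$, and their supports have dimension at most $\nu$. The Gysin map of the zero section kills cycles of dimension less than $\nu$. Hence, by Riemann-Roch \cite[Thm.~18.3]{Fulton}, $\chi^P$ is the degree of the Gysin image of the $\nu$-cycle of $\gr_I\cO_{P_Z}$. This cycle is that of the normal cone to $W\cap P_Z$ in $P_Z$, and the degree is $\Phi(I)$ by \cite[Prop.~6.1(a)]{Fulton}.
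\end{proof}

\begin{lem}\label{gabber2}
The bundle $\cN|_S$ is semipositive.
\end{lem}
\begin{proof}
Let $w\in S$ be a closed point, with maximal ideal $\fm_w\subseteq\cO_{P,w}$. Since $W$ is regular, $I/\fm_wI\to\fm_w/\fm_w^2$ is injective. Every derivation $\cO_P\to\cO_{\PP^m_k}$ restricts to a linear map $I/I^2\to\cO_S$, that is, to a section of $\cN|_S$. We use the derivations given by vector fields on $\PP^m_k$, and those obtained by applying a derivation $A\to k$ to the coefficients of polynomials.

Suppose that $A/\fm^2$ contains a field. It then has a coefficient field, so every linear form on $\fm/\fm^2$ comes from a derivation $A\to k$. Our derivations thus induce all linear forms on $\fm_w/\fm_w^2$, and $\cN|_S$ is globally generated.

Otherwise $A$ has mixed characteristic $p\notin\fm^2$. We may complete $A$, which does not change $\cN|_S$. Then $A$ is a power series ring over the Witt vectors of $k$, and our derivations induce all linear forms on $\fm_w/\fm_w^2$ that vanish on $p$. Let $\varphi$ be the Frobenius lift on $P$ that raises the variables and the homogeneous coordinates to their $p$-th powers. For a function $u$ defined along the closed fibre, put $\theta(u)=(\varphi(u)-u^p)/p$. Then
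\[ \theta(u+v)\equiv\theta(u)+\theta(v)\bmod uv,\qquad\theta(uv)\equiv u^p\theta(v)+v^p\theta(u)\bmod p. \]
So $\theta$ defines a section of $\Fr^*(\cN|_S)$. At $w$ it is induced by a Frobenius-semilinear form on $\fm_w/\fm_w^2$ that takes the value $1$ on $p$. Together with the Frobenius pullbacks of the previous sections, it generates $\Fr^*(\cN|_S)$ at $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Corollary \ref{reduction} we may work in the present setting. Lemmas \ref{gabber1} and \ref{gabber2} and Propositions \ref{compare} and \ref{smooth} give
\[ \delta\,\chi^A(\cO_Y,\cO_Z)=\Phi(I)\ge\Phi(J)=\delta\,e(Y)e(Z).\qedhere \]
\end{proof}

\subsection{The Contribution of the Blowup}
Choose the alteration $Z'\to P_Z$ of Section 2.1 to be regular, and keep the notation $D_I$, $D_J$, $D_\fm$, $R$, $H$, $h$, $Q$ of that section. Put $\kappa=\delta\delta'$ and
\[ \Delta_i=\frac1\kappa\int_Rh^ic(Q)\ge0,\qquad\ep_i=\mu+\sum_{j\ge i}\Delta_j. \]
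The proof of Theorem \ref{A} shows that $\ep_0=\chi^A(\cO_Y,\cO_Z)$. Since $\fm$ is invertible on $Z'$, there is a morphism $Z'\to\wt Z\subseteq\wt X$. Over $E$, the class $h$ is the pullback of the hyperplane class.

\begin{prop}\label{generic}
The divisor $R$ maps into $\Sigma$; hence $\ep_i=\mu$ for $i\ge\tau$. Let $C$ be a component of $\Sigma$ of dimension $i$, and let $R_C$ be the part of $R$ whose components dominate $C$. Then
\[ \frac1\kappa\int_{R_C}h^ic(Q)\ge\deg(C)\,e_C(\cO_Y)\,e_C(\cO_Z). \]
\end{prop}
\begin{proof}
\textbf{Step 1:} (\emph{A new ambient scheme.}) Let $\Pi$ be the open subset of $\Bl_SP$ on which $\fm$ generates the exceptional ideal. It maps to $\wt X$. The strict transform of $W$ is $\Bl_SW=W$, and it lies in $\Pi$ because $\fm\cO_W$ is the ideal of $S$ in $W$. It is regularly embedded in $\Pi$, with ideal $I\cdot(\fm\cO_\Pi)^{-1}$ and normal bundle $\cN\otimes\cO_W(-S)$ \cite[B.6.10]{Fulton}.

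Away from $E$, the scheme $\Pi$ coincides with $P$, and the points of $\Pi$ over $E$ lie over $S$. Near a point of $S$, choose $g_1,\dots,g_a\in I$ whose images form a regular sequence defining $S$ in $\PP^m_k$. Let $t\in\fm$ be a local equation of $E$. Then $t,g_1,\dots,g_a$ is a regular sequence on $\PP^m_{\wt X}$, and $\Pi$ is obtained by adjoining the fractions $g_j/t$. So $\Pi$ is locally the subscheme
\[ tU_j-g_j=0\qquad(1\le j\le a) \]
of $\PP^m_{\wt X}\times\mathbb A^a$. These equations form a regular sequence on every fibre over $E$. Hence $\Pi$ is flat and a local complete intersection over $\wt X$. Setting $t=0$, we see also that $\Pi_E=\Pi\times_{\wt X}E$ is locally the product $E\times_kS\times_k\mathbb A^a$.

By flatness, $\Pi_{\wt Z}=\Pi\times_{\wt X}\wt Z$ is integral and birational to $P_Z$. The inverse image of $\Pi$ under $Z'\to\Bl_SP$ is $Z'-H$. Thus $Z'-H\to\Pi_{\wt Z}$ is an alteration of degree $\delta'$, and the inverse image of $W$ is the divisor $R$. In particular, $R$ maps into $\wt Y\cap\wt Z=\Sigma$. Since $\dim\Sigma=\tau-1$, we get $\Delta_j=0$ for $j\ge\tau$.

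\textbf{Step 2:} (\emph{Localization.}) Let $\eta$ be the generic point of $C$, and let $(B,\fn)=\cO_{\wt X,\eta}$. Base change $\wt Y$, $\wt Z$, $W$ and $\Pi$ from $\wt X$ to $B$, and indicate this by a subscript. The resulting data satisfy the conditions of Notations \ref{setup}. The two subschemes have dimensions $r-i$ and $s-i$, and they meet only in the closed point because $C$ is a component of $\Sigma$. The ideal $\fn\cO_{W_B}$ is invertible by the choice of $W$.

We check the hypotheses of Proposition \ref{singular}. The line bundle $\cO(E)$ is trivial over $B$, so the new normal bundle is the pullback of $\cN$. It is semipositive on the closed fibre by Lemma \ref{gabber2}. The dimension hypothesis reads $m+s-i\ge r-i$, which holds.

Finally, let $w$ be a point of the closed fibre of $W_B$, and let $J_B$ be the ideal of that fibre in $\Pi_B$. The dual of the new map $\lambda$ at $w$ is the first arrow in
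\[ \fn/\fn^2\otimes k(w)\longrightarrow J_B\otimes k(w)\stackrel{d}{\longrightarrow}\Omega_{\Pi_E/k}\otimes k(w). \]
By the local product structure, $\Omega_{E/k}\otimes k(w)$ is a direct summand of the last term. Since $k$ is perfect, $\fn/(\fn^2+tB)$ injects into $\Omega_{E/k}\otimes k(\eta)$. So the kernel of the composite is spanned by $t$, and the cokernel of $\lambda$ at $w$ has dimension at most one.

\textbf{Step 3:} (\emph{The estimate.}) Over $B$ the line bundle $\cO(D_\fm)$ is trivial, so $c(Q)=c(\cN)/(1+R)$ on $R_B$. By Step 1 and \eqref{segre}, the degree $\int_{R_B}c(Q)$ over $k(\eta)$ is $\delta'$ times the number $\Phi(I)$ of the localized data. Proposition \ref{singular} now gives
\[ \int_{R_B}c(Q)\ge\kappa\,e_C(\cO_Y)\,e_C(\cO_Z). \]
The cycle of $R_B$ is the generic fibre of $R_C\to C$. So the $i$-dimensional part of $c(Q)\cap[R_C]$ pushes forward to $\bigl(\int_{R_B}c(Q)\bigr)[C]$. Multiplying by $h^i$ and taking degrees completes the proof.
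\end{proof}

\subsection{Convexity}
Fix $i$ with $0\le i\le s-1$. For divisors $\Gamma$ and $\Gamma'$ on $Z'$, with $\Gamma$ supported on $D_I$, put
\[ \langle\Gamma,\Gamma'\rangle=\frac1\kappa\int_\Gamma\Gamma'\,h^ic(Q). \]
This makes sense because every divisor on the regular scheme $Z'$ is Cartier. On divisors supported on $D_I$, the pairing is symmetric. We shall use twice the fact that, for $\Gamma$ supported on $D_I$ and any divisor class $\xi$,
\begin{equation}\label{vanish}
\int_\Gamma\xi^jc(\cN)=0\qquad\text{if } 0\le j\le s-1.
\end{equation}
Indeed, $\xi^j\cap[\Gamma]$ has dimension $\nu-1-j\ge m>\dim S$, so it pushes forward to zero on $S$.

\begin{lem}\label{negative}
The pairing is negative semidefinite on divisors supported on $D_I$. For such a divisor $\Gamma$, we have $\langle\Gamma,D_I\rangle=-\kappa^{-1}\int_\Gamma h^ic(Q)$.
\end{lem}
\begin{proof}
Let $\Gamma_1,\dots,\Gamma_l$ be the components of $D_I$. Lemma \ref{chern} gives $\langle\Gamma_a,\Gamma_b\rangle\ge0$ for $a\ne b$. The $\Gamma_a$ lie over the closed point, so $D_\fm=\sum c_a\Gamma_a+D'$, where all $c_a>0$ and $D'$ is effective and contains no $\Gamma_a$. By Lemma \ref{chern} again,
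\[ \Bigl\langle\Gamma_a,\sum_bc_b\Gamma_b\Bigr\rangle\le\langle\Gamma_a,D_\fm\rangle=-\frac1\kappa\int_{\Gamma_a}h^{i+1}c(Q)\le0. \]
Now apply Lemma \ref{zariski}. The second assertion follows from $D_I\,c(Q)=c(\cN)-c(Q)$ and \eqref{vanish}.
\end{proof}

\begin{lem}\label{DJ}
$\kappa^{-1}\int_{D_J}h^ic(Q)=\ep_{i+1}$.
\end{lem}
\begin{proof}
We have $R\cdot[D_J]=D_J\cdot[R]=-h\cap[R]$, and
\[ \frac1{1+D_I}=\frac1{1+D_J}-\frac{R}{(1+D_I)(1+D_J)}. \]
Hence
\[ \int_{D_J}h^ic(Q)=\int_{D_J}\frac{h^ic(\cN)}{1+D_J}+\int_R\frac{h^{i+1}c(Q)}{1-h}. \]
The last term is $\kappa\sum_{j>i}\Delta_j$. It remains to show that the first term on the right is $\kappa\mu$.

Since $h=-D_J-H$, the class $(h^i-(-D_J)^i)\cap[D_J]$ is supported on $D_J\cap H$. Its dimension is $\nu-1-i\ge m$. The natural map $D_J\to\PP(\cV)$ sends $D_J\cap H$ into $\PP(\ker\lambda)$, as $\fm$ fails to generate $\cO(-D_J)$ at the points of $H$. By Proposition \ref{smooth}, $\ker\lambda$ has rank $(\nu+1)-n=m-r+1$, so $\dim\PP(\ker\lambda)=m-1$. Our class therefore pushes forward to zero on $\PP(\cV)$.

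Since $c(\cN)/(1+D_J)$ is pulled back from $\PP(\cV)$, we may replace $h^i$ by $(-D_J)^i$ in the integral. Using \eqref{vanish}, we then find
\[ \int_{D_J}\frac{(-D_J)^ic(\cN)}{1+D_J}=\int_{D_J}\frac{c(\cN)}{1+D_J}-\sum_{j<i}\int_{D_J}(-D_J)^jc(\cN)=\delta'\Phi(J)=\kappa\mu.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
The $\ep_i$ of Section 3.3 are nonincreasing, start at $\chi^A(\cO_Y,\cO_Z)$, and equal $\mu$ for $i\ge\tau$. The required inequality is trivial for $i\ge\tau$. So let $i<\tau$. Then $i\le s-1$, since $\Sigma\subseteq\wt Z\cap E$.

On $R$ we have $D_J=-h$. Together with Lemmas \ref{negative} and \ref{DJ}, this gives
\begin{gather*}
\langle R,D_J\rangle=-\Delta_{i+1},\qquad\langle R,R\rangle=\langle R,D_I\rangle-\langle R,D_J\rangle=\Delta_{i+1}-\Delta_i,\\
\langle D_J,D_J\rangle=\langle D_J,D_I\rangle-\langle D_J,R\rangle=-\ep_{i+1}+\Delta_{i+1}=-\ep_{i+2}.
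\end{gather*}

Write $R=R'+R''$, where $R'$ is the sum of the $R_C$ over the $i$-dimensional components $C$ of $\Sigma$. The image of a component of $R''$ is an irreducible closed subset of $\Sigma$, so it cannot contain any such $C$ without being equal to it. Hence $R'\cap R''$ has image of dimension less than $i$, and $\langle R',R''\rangle=0$. Likewise $\langle R',D_J\rangle=0$, because $h^{i+1}$ vanishes on the image of $R'$. By Lemma \ref{negative} and Proposition \ref{generic},
\[ \langle R',R'\rangle=\langle R',R\rangle=\langle R',D_I\rangle\le-\sigma_i. \]
Therefore
\[ \langle R'',D_J\rangle=-\Delta_{i+1},\qquad-\langle R'',R''\rangle\le\Delta_i-\Delta_{i+1}-\sigma_i. \]
The pairing is negative semidefinite, so the Cauchy-Schwarz inequality for $R''$ and $D_J$ gives
\[ \Delta_{i+1}^2\le\ep_{i+2}\,(\Delta_i-\Delta_{i+1}-\sigma_i). \]
Consequently
\[ \ep_i=\ep_{i+2}+\Delta_{i+1}+\Delta_i\ge\ep_{i+2}+2\Delta_{i+1}+\frac{\Delta_{i+1}^2}{\ep_{i+2}}+\sigma_i=\frac{\ep_{i+1}^2}{\ep_{i+2}}+\sigma_i.\qedhere \]
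\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Since $\ep_{i+1}^2/\ep_{i+2}\ge2\ep_{i+1}-\ep_{i+2}$, Theorem \ref{D} gives
\[ \ep_i-\ep_{i+1}\ge(\ep_{i+1}-\ep_{i+2})+\sigma_i. \]
By descending induction, $\ep_i-\ep_{i+1}\ge\sum_{j\ge i}\sigma_j$. Summing over $i$ proves (a).

Theorem \ref{D} also shows that the ratios $\ep_i/\ep_{i+1}$ do not increase with $i$, and that $\ep_{\tau-1}/\ep_\tau\ge1+\sigma_{\tau-1}/\mu$. Multiplying the ratios for $0\le i<\tau$ proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Lemma \ref{basechange} we may assume that $k$ is algebraically closed. If $\tau=0$, then Theorem \ref{D} gives $\chi^A(M,N)=\ep_0=\mu$. If $\tau\ge1$, then $\Sigma$ has a component of dimension $\tau-1$, and $\sigma_{\tau-1}\ge1$ because $M$ and $N$ are equidimensional. The first inequality now follows from Theorem \ref{C}(b). The second is Bernoulli's inequality.
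\end{proof}

\subsection{Sharpness}
For a complementary pair we have $\tau\le\min(\dim M,\dim N)\le n/2$. The following example covers this whole range.

\begin{exmp}\label{sharp}
Let $1\le\tau\le n/2$, and let $x_1,\dots,x_\tau,y_1,\dots,y_\tau,z_1,\dots,z_{n-2\tau}$ be a regular system of parameters of $A$. For integers $1\le b\le a$, put
\[ M=A/(y_1,\dots,y_\tau,z_1,\dots,z_{n-2\tau}),\qquad N=A/(y_1^a-x_1^{a+b},\dots,y_\tau^a-x_\tau^{a+b}). \]
These are complete intersections, so $\chi^A(M,N)=\ell(M\otimes_AN)=(a+b)^\tau$. Also $\mu=a^\tau$, and $\Sigma$ is the linear space $y=z=0$, of dimension $\tau-1$.

Put $t=x_1$, $X_j=x_j/t$ and $Y_j=y_j/t$. At the generic point of $\Sigma$, the stalk of $\wt M$ is a regular local ring. The stalk of $\wt N$ is defined by $Y_1^a-t^b$ and by $Y_j^a-X_j^{a+b}Y_1^a$ for $j\ge2$. The initial forms of these elements are a regular sequence of degrees $b,a,\dots,a$. Hence $\sigma_{\tau-1}=ba^{\tau-1}$, and Theorem \ref{C}(b) is an equality.

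For $b=1$ and $a\to\infty$, the ratio $(\chi^A(M,N)-\mu)/\sigma_{\tau-1}$ tends to $\tau$. So no coefficient in Theorem \ref{C}(a) can be increased. The first inequality of Theorem \ref{B} is an equality when $a=b=1$, where it reads $\chi^A(M,N)\ge2^\tau$, and also when $\tau=b=1$.
\end{exmp}

When both $\mu$ and $\tau$ exceed $1$, we do not know the best bound that depends on these two numbers alone. In the examples above, $\chi^A(M,N)\ge\mu+2^\tau-1$. We have not been able to decide whether this holds for all equidimensional complementary pairs, even in characteristic zero.

\end{document}
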